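\documentclass[reqno]{amsart}

\usepackage{amssymb,mathtools,booktabs}
\usepackage[shortlabels]{enumitem}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\sign}{sign}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\setlist[enumerate]{itemsep=3pt}
\setlist[itemize]{itemsep=3pt}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Ob}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\p}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
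\newcommand{\cOm}{\overline{\Omega}}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{#1}}

\numberwithin{equation}{section}

\begin{document}

\title[Asymptotic stability of potential flows]{Asymptotic stability of potential flows past obstacles for 2D Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
D'Alembert's paradox concerns steady potential flow, and Birkhoff objected that such a flow need not be stable. Its stagnation points are typically hyperbolic, and near them the strain generated by an arbitrarily small bounded vorticity can exceed that of the flow itself.

We settle the stability question in two dimensions. A potential flow past finitely many smooth obstacles is asymptotically stable under small Yudovich perturbations, in the sense of convergence on bounded sets, if and only if its slip velocity changes sign on every obstacle. This includes all flows without circulation. In the stable case the total drag tends to zero, and compactly supported vorticity leaves bounded sets exponentially fast. We determine the optimal exponent.
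\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Potential flow past a body is one of the oldest solutions of the Euler equations. D'Alembert found in 1752 that it exerts no drag, and the Kutta--Joukowski theorem gives its lift in terms of the circulation. Both statements concern a steady and exactly irrotational flow. They say nothing about a stream that carries a small amount of vorticity.

In his discussion of the paradoxes of ideal flow, Birkhoff~\cite{Birkhoff} pointed out that there was no reason to assume these steady flows stable. Later work supports the doubt. The stream attaches to the body and leaves it at hyperbolic stagnation points, and such points make the linearized equations exponentially unstable in the energy norm~\cite{FV,LH}. In two dimensions, a hyperbolic point on a wall is the setting for double exponential growth of the vorticity gradient~\cite{KS}. In three dimensions, Hoffman and Johnson~\cite{HJ} have argued from computations that instability of the potential flow is what produces drag.

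In the plane, solutions with bounded vorticity exist for all time by Yudovich's theory~\cite{Yudovich}, so Birkhoff's objection becomes a definite question.

\vspace{0.5em}
\begin{center}
\textit{Does a slightly rotational flow past an obstacle return to the potential flow,\\ and does its drag tend to zero?}
\end{center}
\vspace{0.5em}

We answer this question for every potential flow past finitely many smooth obstacles. The main tool comes from the work of Guo and Luo~\cite{GL1} on shear flows in an infinite channel. They showed that vorticity escapes downstream by following a weighted $L^1$ mass, whose nonlinear term is a double integral in which the two points can exchange roles. We show that the same exchange removes the logarithmic loss in the strain at a stagnation point.

Let $\Ob_1,\dots,\Ob_N\subset\R^2$, $N\ge1$, be pairwise disjoint compact sets, each bounded by a $C^\infty$ Jordan curve. Put $\Om=\R^2\setminus\bigcup_j\Ob_j$ and $\Om_R=\Om\cap\{|z|<R\}$, where $z=(x,y)$. On $\p\Ob_j$, let $n$ be the unit normal pointing into the fluid and $\tau$ the counterclockwise unit tangent. Given $\gamma_1,\dots,\gamma_N\in\R$, the \emph{potential flow} $U\in C^\infty(\cOm)$ is the unique solution of
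\begin{equation}\label{eq:U}
\Div U=\curl U=0,\quad U\cdot n|_{\p\Om}=0,\quad \int_{\p\Ob_j}U\cdot\tau=\gamma_j,\quad \lim_{|z|\to\infty}U=(1,0).
\end{equation}
We write $\Gamma=\sum_j\gamma_j$. A perturbed flow $v=U+u$ with vorticity $\om$ satisfies
\begin{equation}\label{eq:euler}
\begin{cases}
\p_t\om+(U+u)\cdot\nabla\om=0,\\
\om|_{t=0}=\om_{in}.
\end{cases}
\end{equation}
Here $u$ is the divergence-free field with curl $\om$ that is tangent to $\p\Om$, vanishes at infinity, and has no circulation around any obstacle. The last condition is preserved in time by Kelvin's theorem.

\subsection{Main result}

Stability is decided by one condition on the slip velocity:
\begin{equation}\tag{H}\label{H}
U\cdot\tau\ \text{ takes both signs on }\p\Ob_j,\quad\text{for every }j=1,\dots,N.
\end{equation}
We measure perturbations by the conserved quantity
\[
[\om]:=\|\om\|_{L^\infty}+\|\om\|_{L^1}^{1/2}\|\om\|_{L^\infty}^{1/2}.
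\]

\begin{theorem}\label{thm:main}
Let $U$ be the potential flow \eqref{eq:U}.
\begin{enumerate}[{\rm(i)}]
\item If \eqref{H} holds, there are $\ep,C>0$, depending only on $U$, with the following property. For any $\om_{in}\in L^1\cap L^\infty(\Om)$ with $[\om_{in}]\le\ep$, the Yudovich solution of \eqref{eq:euler} satisfies $\sup_{t\ge0}\|u(t)\|_{L^\infty(\Om)}\le C[\om_{in}]$ and
\begin{equation}\label{eq:main}
\lim_{t\to\infty}\big(\|\om(t)\|_{L^1(\Om_R)}+\|u(t)\|_{L^\infty(\Om_R)}\big)=0\quad\text{for every }R>0.
\end{equation}
\item If \eqref{H} fails, then for every $\ep>0$ there is a nonzero steady solution of \eqref{eq:euler} which is Lipschitz, has compact support in $\Om$, and satisfies $\|\om\|_{L^1}+\|\om\|_{L^\infty}\le\ep$.
\end{enumerate}
\end{theorem}

We call $U$ \emph{asymptotically stable} when the conclusion of (i) holds. In the two classical cases the criterion is explicit.

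\begin{corollary}\label{cor:classical}
If $\gamma_1=\dots=\gamma_N=0$, then $U$ is asymptotically stable, whatever the number, shape and position of the obstacles.

If $N=1$ and $\kappa$ is the logarithmic capacity of the obstacle, then $U$ is asymptotically stable if and only if $|\Gamma|<4\pi\kappa$.
\end{corollary}

\begin{remark}[The class of perturbations]
No sign, symmetry or continuity is required of $\om_{in}$. Its support may be unbounded and may contain the stagnation points. Its $L^1$ norm may be large if its amplitude is correspondingly small.
\end{remark}

\begin{remark}[The mode of convergence]
All $L^p(\Om)$ norms of $\om$ are conserved, so its decay can only be local. Particles on $\p\Om$ stay there, so $L^1(\Om_R)$ cannot be replaced by $L^\infty(\Om_R)$ in the first term of \eqref{eq:main}.
\end{remark}

\subsection{Exponential decay and the optimal rate}

Under \eqref{H}, the set $\PP$ of zeros of $U$ in $\cOm$ consists of two points on each obstacle, and the strain rate $\lambda_p=|\p_\tau(U\cdot\tau)(p)|$ is positive at each of them. For $q,p\in\PP$, write $q\to p$ if a nonconstant trajectory of $U$ in $\cOm$ tends to $q$ in the past and to $p$ in the future. This relation has no cycles. These facts are proved in Section~\ref{sec:streamlines}. Define
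\begin{equation}\label{eq:Tstar}
T_*:=\max\Big\{\frac1{\lambda_{p_1}}+\dots+\frac1{\lambda_{p_k}}\ :\ p_1\to\dots\to p_k,\ k\ge1\Big\}.
\end{equation}
For the unit disk, $T_*=(1-\Gamma^2/16\pi^2)^{-1/2}$.

\begin{theorem}\label{thm:rate}
Assume \eqref{H} and let $T>T_*$. There is $\ep=\ep(U,T)>0$ such that, if $[\om_{in}]\le\ep$ and $\om_{in}$ vanishes outside $\Om_R$ for some $R>0$, then for all $t\ge0$
\begin{align}
\|\om(t)\|_{L^1(\Om_R)}&\le C\|\om_{in}\|_{L^\infty}\,e^{-t/T},\label{eq:rate}\\
\|u(t)\|_{L^\infty(\Om_R)}&\le C\|\om_{in}\|_{L^\infty}\,(1+t)^{-1},\label{eq:rateu}
\end{align}
with $C=C(U,T,R)$. For $0<T<T_*$, there is no $\ep>0$ for which \eqref{eq:rate} holds in this form.
\end{theorem}

\subsection{Drag and lift}

Let $P$ be the pressure, and let $\mathbf F_j(t)=-\int_{\p\Ob_j}Pn$ be the force on $\Ob_j$. In the potential flow this force is $\mathbf F_j^U=\frac12\int_{\p\Ob_j}|U|^2n$. The laws of d'Alembert and Kutta--Joukowski hold for the perturbed flow in the long-time limit.

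\begin{theorem}\label{thm:force}
For the solutions in Theorem~\ref{thm:main}{\rm(i)}, $\mathbf F_j(t)\to\mathbf F_j^U$ for every $j$, and
\[
\lim_{t\to\infty}\sum_{j=1}^N\mathbf F_j(t)=(0,-\Gamma).
\]
If $\om_{in}$ has bounded support, the errors are $O(1/t)$.
\end{theorem}

\subsection{Comparison of stability results}

Table~\ref{tab} lists the closest nonlinear convergence results for the 2D Euler equations without inflow. To our knowledge, no such result was available for a flow past an obstacle, even a disk.

\begin{table}[ht]
\centering
\small
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{@{}llll@{}}
\toprule
\textbf{Steady flow}&\textbf{Perturbation}&\textbf{Velocity converges}&\textbf{Reference}\\
\midrule
Periodic monotone shear&Gevrey&to a nearby shear&\cite{BM,IJ,MZ}\\
Shear in $\R\times[0,1]$&$L^\infty$&locally&\cite{GL1}\\
Couette, channel or plane&$L^\infty$, nonnegative&globally&\cite{GL2}\\
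\midrule
Flow past obstacles&$L^1\cap L^\infty$&locally&This paper\\
\bottomrule
\end{tabular}
\medskip
\caption{Nonlinear convergence near steady 2D Euler flows.}
\label{tab}
\end{table}

\subsubsection{Escape of vorticity}

The closest work is~\cite{GL1}. It treats shear flows of small curvature that are positive inside the channel, and it uses the exponential decay of the Biot--Savart kernel there. Guo, Luo and Qin~\cite{GLQ} showed that the interior stagnation line of Couette flow carries small steady vortices, while~\cite{GL2} obtains damping in the presence of this line under a sign condition. In all three papers the streamlines are parallel. The flows considered here have hyperbolic points, and their kernel decays only like the inverse distance.

In bounded domains with an inlet and an outlet, the washing out and trapping of vorticity were studied by Morgulis and Yudovich~\cite{MY} and by Govorukhin, Morgulis and Vladimirov~\cite{GMV}. See~\cite{GW} for strictly positive shear flows in finite pipes.

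\subsubsection{Exterior domains}

For a fluid at rest at infinity, Marchioro~\cite{Marchioro} and Iftimie, Lopes Filho and Nussenzveig Lopes~\cite{ILL} bounded the spreading of vorticity outside an obstacle. In a uniform stream, steady flows with concentrated vortices were constructed by Turkington~\cite{Turkington} and by Elcrat and Miller~\cite{EM}. Theorem~\ref{thm:main} determines exactly when steady vortices can be arbitrarily weak.

\subsection{Methodology and outline}

Let $h$ be the distance to $\p\Om$. Near a stagnation point $p$, the potential flow moves particles toward or away from the wall at the relative rate $U\cdot\nabla h/h\approx\mp\lambda_p$. A vorticity of size $\ep$ can contribute $\ep\log(1/h)$ to this rate, as in the example of Bahouri and Chemin~\cite{BC}. Hence the perturbation may dominate along individual trajectories, however small $\ep$ is. We show that it is small on average with respect to the measure $h^\beta|\om|\,dz$, for every $\beta>-1$.

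\begin{itemize}
\item Section~\ref{sec:yudovich} collects the estimates on the Biot--Savart law.
\item Section~\ref{sec:streamlines} describes the streamlines of $U$ under \eqref{H}.
\item Section~\ref{sec:stability} proves Theorems~\ref{thm:main}(i), \ref{thm:rate} and~\ref{thm:force}. We use the weight $h^\beta$ with $\beta>0$ where the stream attaches and $\beta<0$ where it separates. As in~\cite[Section~4]{GL1}, we order the two points in the nonlinear term by their distance to the wall and integrate out the nearer one. We then pass through the stagnation points in the order in which the stream visits them.
\item Section~\ref{sec:trapping} constructs the steady vortices of Theorem~\ref{thm:main}(ii).
\item Section~\ref{sec:discussion} states what is left open.
\end{itemize}

\section{Yudovich solutions in the exterior domain}\label{sec:yudovich}

We identify $z=(x,y)$ with $x+iy$, and write $z^\perp=(-y,x)$ and $\nabla^\perp=(-\p_y,\p_x)$. For a vector field $V$ we put $V^*=V^x-iV^y$. This function is holomorphic wherever $V$ is free of divergence and curl. In particular,
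\begin{equation}\label{eq:laurent}
U^*(z)=1+\frac{\Gamma}{2\pi iz}+O(|z|^{-2})\quad\text{as }|z|\to\infty.
\end{equation}
Since $U$ is tangent to $\p\Om$, it has a stream function $\Psi$, with $U=\nabla^\perp\Psi$. We extend $\Psi$ smoothly to $\R^2$. The extended field $U$ is globally Lipschitz, and its flow $Y_t$ preserves $\Om$ and $\p\Om$.

Place the origin in the interior of $\Ob_1$. Fix $R_0$ such that the obstacles lie in $\{|z|<R_0\}$ and
\begin{equation}\label{eq:R0}
U^x\ge\tfrac34\quad\text{for }|z|\ge R_0.
\end{equation}
Fix also $h_0\in(0,1]$ such that $h(z)=\dist(z,\p\Om)$ is smooth on $\cOm\cap\{h\le h_0\}$. Implicit constants depend only on $\Om$ and $U$ unless stated otherwise.

\subsection{The Green function and Biot--Savart law}

The velocity is
\[
u(z)=\int_\Om K(z,w)\om(w)\,dw,
\]
where $K(\cdot,w)$ is the unique divergence-free field with curl $\delta_w$ that is tangent to $\p\Om$, vanishes at infinity, and has zero circulations. Let $K_0(z)=z^\perp/(2\pi|z|^2)$.

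\begin{lemma}\label{lem:kernel}
The regular part $H(z,w)=K(z,w)-K_0(z-w)$ is continuous on $\Om\times\Om$, and
\begin{equation}\label{eq:kernel}
|K(z,w)|\lesssim\frac1{|z-w|},\qquad|\nabla_zK(z,w)|\lesssim\frac1{|z-w|^2}+\frac1{|z-w|}.
\end{equation}
\end{lemma}

\begin{proof}
The set $\Om'=\{1/z:z\in\Om\}\cup\{0\}$ is a smooth bounded domain. Its Dirichlet Green function satisfies the classical bounds $|\nabla_\zeta^kG'(\zeta,\zeta')|\lesssim|\zeta-\zeta'|^{-k}$ for $k=1,2$. With $G(z,w)=G'(1/z,1/w)$, we have
\[
K(z,w)=\nabla_z^\perp G(z,w)+\sum_jc_j(w)\Theta_j(z).
\]
Here $c_j(w)\in[0,1]$ is the harmonic measure of $\p\Ob_j$, and $\Theta_j$ is the tangent field without divergence or curl that vanishes at infinity and has circulation $\delta_{jk}$ around $\Ob_k$. This formula gives the continuity of $H$.

Note that $|z|\gtrsim1$ on $\Om$. If $|w|\le2R_0$, then \eqref{eq:kernel} follows from the chain rule, the identity $|1/z-1/w|=|z-w|/(|z||w|)$, and the bound $|\Theta_j|+|\nabla\Theta_j|\lesssim|z|^{-1}\lesssim|z-w|^{-1}$.

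If $|w|\ge2R_0$, then $K_0(\cdot-w)$ has zero flux and zero circulation on each $\p\Ob_j$. Thus $H(\cdot,w)$ is the gradient of the bounded harmonic function with Neumann data $-K_0(\cdot-w)\cdot n$. These data are $O(|w|^{-1})$ in $C^3(\p\Om)$. Elliptic estimates give $|H|+|\nabla_zH|\lesssim|w|^{-1}|z|^{-2}\lesssim|z-w|^{-1}$, and \eqref{eq:kernel} follows again.
\end{proof}

The next lemma isolates the integral responsible for the logarithmic loss.

\begin{lemma}\label{lem:velocity}
For $\om\in L^1\cap L^\infty(\Om)$,
\begin{equation}\label{eq:uinfty}
\|u\|_{L^\infty}\lesssim\sup_z\int_\Om\frac{|\om(w)|}{|z-w|}\,dw\lesssim\|\om\|_{L^1}^{1/2}\|\om\|_{L^\infty}^{1/2}.
\end{equation}
If $z\in\Om$, $h(z)\le h_0$ and $0<r\le1$, then
\begin{equation}\label{eq:normal}
\frac{|u\cdot\nabla h|(z)}{h(z)}\lesssim[\om]\log\frac er+\int_{h(z)\le|z-w|\le r}\frac{|\om(w)|}{|z-w|^2}\,dw.
\end{equation}
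\end{lemma}

\begin{proof}
For \eqref{eq:uinfty}, split the integral at $|z-w|^2=\|\om\|_{L^1}/\|\om\|_{L^\infty}$.

Let $z'$ be the boundary point nearest to $z$, and write $h=h(z)$. Since $\nabla h(z)=n(z')$ and $u(z')\cdot n(z')=0$, we have $|u\cdot\nabla h|(z)\le|u(z)-u(z')|$. The region $|z-w|\le2h$ contributes $O(h\|\om\|_{L^\infty})$ to this difference. In the remaining region we apply \eqref{eq:kernel} on the segment $[z,z']\subset\cOm$, and obtain the bound
\[
Ch\int_{|z-w|\ge2h}\Big(\frac1{|z-w|^2}+\frac1{|z-w|}\Big)|\om(w)|\,dw.
\]
By \eqref{eq:uinfty}, the second term of the integral is $O([\om])$, and so is the part of the first with $|z-w|\ge1$. The part with $r\le|z-w|\le1$ is at most $2\pi\|\om\|_{L^\infty}\log(1/r)$. What is left is bounded by the integral in \eqref{eq:normal}.
\end{proof}

\subsection{The Yudovich theory}

We use the standard well-posedness theory in the following form; see~\cite{Yudovich,MP}, and~\cite{Kikuchi} for exterior domains. For $\om_{in}\in L^1\cap L^\infty(\Om)$, problem \eqref{eq:euler} has a unique global weak solution in this class. The velocity $v=U+u$ is bounded, continuous, and log-Lipschitz in space uniformly in time. Its flow $Z_{t,t'}$, from time $t'$ to time $t$, consists of area-preserving homeomorphisms of $\cOm$ that preserve $\p\Om$, and $\om(t)\circ Z_{t,0}=\om_{in}$.

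In particular $[\om(t)]=[\om_{in}]$, so \eqref{eq:uinfty} gives the uniform bound on $u$ in Theorem~\ref{thm:main}(i). If $\Lambda$ is the Lipschitz constant of $U$, Gr\"onwall's inequality gives
\begin{equation}\label{eq:gronwall}
|Z_{t,t'}(z)-Y_{t-t'}(z_0)|\le\big(|z-z_0|+C[\om_{in}]\,|t-t'|\big)e^{\Lambda|t-t'|}.
\end{equation}

\section{Streamlines of the potential flow}\label{sec:streamlines}

\subsection{Stagnation points}

The first lemma does not require \eqref{H}.

\begin{lemma}\label{lem:expansion}
Let $p\in\p\Om$ and $U(p)=0$. In rotated coordinates centered at $p$ with $n(p)=(0,1)$, there are an integer $k\ge1$ and a real number $b\ne0$ such that
\begin{equation}\label{eq:expansion}
U^*(z)=bz^k+O(|z|^{k+1}),\qquad z\in\cOm.
\end{equation}
\end{lemma}

\begin{proof}
By the Kellogg--Warschawski theorem~\cite[Chapter~3]{Pommerenke}, the Riemann map of a $C^\infty$ Jordan domain is smooth up to the boundary, with nonvanishing derivative. Hence there is a conformal map $f$ from an upper half-disk onto a one-sided neighborhood of $p$ in $\Om$, smooth up to the diameter, which it maps into $\p\Om$, with $f(0)=0$ and $f'(0)=1$. Since $U$ is tangent to $\p\Om$, the function $(U^*\circ f)f'$ is real on the diameter. It therefore extends holomorphically by reflection, with real Taylor coefficients. It is not identically zero, by \eqref{eq:laurent} and unique continuation. Its leading term gives \eqref{eq:expansion}.
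\end{proof}

We call $k$ the order of the zero. It follows that $U$ has finitely many zeros in $\cOm$. If $k=1$, then $U=(bx,-by)+O(|z|^2)$ and $\lambda_p=|b|$. We then call $p$ an \emph{attachment point} if $b>0$ and a \emph{separation point} if $b<0$.

\begin{lemma}\label{lem:count}
Assume \eqref{H}. Then the zeros of $U$ in $\cOm$ are one attachment point and one separation point on each $\p\Ob_j$. Moreover, $U$ has no nonconstant periodic trajectory in $\cOm$.
\end{lemma}

\begin{proof}
Let $k_j$ be the number of zeros on $\p\Ob_j$ and $k_0$ the number in $\Om$, counted with their orders. Go around $\p\Ob_j$ counterclockwise, avoiding each zero by a small arc in the fluid. Between zeros the complex product $U^*\tau$ is real and nonzero, and $\tau$ makes one full turn. By \eqref{eq:expansion}, the arc at a zero of order $k$ adds $k\pi+o(1)$ to $\arg U^*$. So $U^*$ has winding number $k_j/2-1$ along this curve. Its winding number along a large circle is zero by \eqref{eq:laurent}. The argument principle gives
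\[
k_0+\sum_{j=1}^N\Big(\frac{k_j}2-1\Big)=0.
\]
Under \eqref{H}, each $\p\Ob_j$ contains at least two distinct zeros. Hence $k_0=0$, and each $\p\Ob_j$ contains exactly two zeros, both simple. The derivative $b=\p_\tau(U\cdot\tau)$ has opposite signs at them.

All the winding numbers above therefore vanish, and $U^*$ has winding number zero along every closed curve in $\Om$. Along a periodic trajectory it would be $\pm1$. No $\p\Ob_j$ is a periodic trajectory either, since it contains zeros.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:classical}, given Theorem~\ref{thm:main}]
If $\gamma_j=0$, then $U\cdot\tau$ has mean zero and finitely many zeros on $\p\Ob_j$, so it takes both signs.

If $N=1$, let $f$ map $\{|\zeta|>\kappa\}$ conformally onto $\Om$, with $f(\zeta)=\zeta+O(1)$. Then $(U^*\circ f)f'=1-\kappa^2/\zeta^2+\Gamma/(2\pi i\zeta)$, and so
\[
(U\cdot\tau)\big(f(\kappa e^{i\vartheta})\big)=\frac1{|f'(\kappa e^{i\vartheta})|}\Big(\frac\Gamma{2\pi\kappa}-2\sin\vartheta\Big).
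\]
This takes both signs exactly when $|\Gamma|<4\pi\kappa$.
\end{proof}

\subsection{Connections between stagnation points}

Let $\UU=\{x<-R_0\}$ be the upstream region.

\begin{lemma}\label{lem:orbits}
Assume \eqref{H}.
\begin{enumerate}[{\rm(i)}]
\item Every backward trajectory of $U$ in $\cOm$ enters $\UU$ or converges to a point of $\PP$.
\item There is no cycle $p_1\to\dots\to p_k\to p_1$ with $k\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that a bounded backward trajectory converges to a point of $\PP$. Its limit set is nonempty and connected, and lies in the same level set of $\Psi$ as the trajectory. Suppose it contains a point $w\notin\PP$. Near $w$, that level set is a single arc of the trajectory through $w$. So the given trajectory passes through $w$ at a sequence of times tending to $-\infty$. It is then periodic, contrary to Lemma~\ref{lem:count}. The limit set is thus a connected subset of the finite set $\PP$.

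Suppose a backward trajectory never enters $\UU$. By \eqref{eq:R0}, a backward excursion in $\{|z|\ge R_0\}$ that starts at abscissa $x_0$ lasts at most $\frac43(x_0+R_0)$. Hence the trajectory is bounded, and (i) follows.

For (ii), take a cycle of minimal length. Its points and connecting trajectories form an invariant Jordan curve $\Sigma\subset\cOm$. If $\Sigma$ encloses a point of $\Om$, it encloses one with $\Psi(z)\notin\Psi(\PP)$, because $\nabla\Psi\ne0$ in $\Om$. The trajectory of this point is bounded and cannot converge to $\PP$, which is impossible. Otherwise the inside of $\Sigma$ lies in one obstacle $\Ob_j$, and then $\Sigma=\p\Ob_j$. But both arcs of $\p\Ob_j$ run from the attachment point to the separation point, so they do not form a cycle.
\end{proof}

\section{Stability in the presence of stagnation points}\label{sec:stability}

In this section we assume \eqref{H} and $0<[\om_{in}]\le\ep$. We always take $\ep$ so small that $\|u\|_{L^\infty}\le\frac14$. Then \eqref{eq:R0} gives
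\begin{equation}\label{eq:drift}
v^x\ge\tfrac12\quad\text{for }|z|\ge R_0.
\end{equation}
We use the normalized density and its mass,
\[
\rho=\frac{|\om|}{\|\om_{in}\|_{L^\infty}}\in[0,1],\qquad m(S,t)=\int_S\rho(z,t)\,dz\quad(S\subset\cOm).
\]

\subsection{Decay of the weighted mass}

Fix $\eta\in(0,1)$ and $p\in\PP$, and write $\lambda=\lambda_p=|b|$. Near $p$ we use the coordinates $(s,h)$, where $s$ is the signed arclength from $p$ to the nearest boundary point. By \eqref{eq:expansion}, and because $U\cdot\nabla h$ vanishes for $h=0$,
\begin{equation}\label{eq:local}
U\cdot\nabla s=bs+O(s^2+h^2),\qquad U\cdot\nabla h=\big(-b+O(|s|+h)\big)h.
\end{equation}
For small $a\in(0,h_0/2)$, define the box, its core and a cutoff by
\begin{gather*}
Q_p=\{|s|\le2a,\ 0\le h\le2a\},\qquad A_p=\{|s|<a,\ 0\le h<a\},\\
\chi=\min\{a,\ 2a-|s|,\ 2a-h\}\ \text{ on }Q_p,\qquad\chi=0\ \text{ on }\cOm\setminus Q_p.
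\end{gather*}
The set $Q_p\setminus A_p$ is the union of the top $\{a\le h\le2a,\ |s|\le h\}$ and the sides $\{a\le|s|\le2a,\ 0\le h\le|s|\}$. At an attachment point, let the \emph{entrance} $E_p$ be the top and the \emph{exit} $X_p$ the sides. At a separation point we exchange the two.

We fix $a=a(U,\eta)$ so small that the following hold.
\begin{enumerate}[(a)]
\item On $Q_p$ the function $s$ is $2$-Lipschitz and $dz\le2\,ds\,dh$. The cutoff $\chi$ is $2$-Lipschitz on $\cOm$.
\item $|U\cdot\nabla h+bh|\le\frac\eta3\lambda h$ on $Q_p$, and $U\cdot\nabla\chi\le-\frac12\lambda a$ almost everywhere on $X_p$.
\item If $z\in E_p$ and $\Psi(z)\in\Psi(\PP)$, then $Y_t(z)\to p$ as $t\to+\infty$.
\end{enumerate}
Property (a) holds because the coordinate map is an isometry to first order at $p$, and (b) follows from \eqref{eq:local}. For (c), the set $\Psi(\PP)$ is finite, so $\Psi(z)=\Psi(p)$ when $a$ is small. By the Morse lemma, this level set consists near $p$ of the wall and one arc normal to it. The entrance meets only the normal arc at an attachment point, and only the wall at a separation point. In either case \eqref{eq:local} shows that the motion along it is toward $p$.

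Let $\beta>0$ at an attachment point and $-1<\beta<0$ at a separation point, so that $\beta b=|\beta|\lambda$. Define the weighted mass
\begin{equation}\label{eq:M}
M(t)=\int_\Om\chi\,h^\beta\rho(z,t)\,dz.
\end{equation}
Since $\beta>-1$ and $\rho\le1$, it is bounded independently of the solution.

\begin{proposition}\label{prop:mass}
There are $\ep,C>0$, depending only on $U,\eta,\beta$, such that if $[\om_{in}]\le\ep$, then $M$ is Lipschitz and, for almost every $t$,
\begin{equation}\label{eq:mass}
\frac{dM}{dt}\le-(1-\eta)|\beta|\lambda\,M+C\int_{E_p}h^\beta\rho\,dz.
\end{equation}
\end{proposition}

\subsection{Estimates for the nonlinear part}

We will use \eqref{eq:normal} with $r=\chi(z)/4$. This leads to the integral
\[
J(z)=\int_{h(z)\le|z-w|\le\chi(z)/4}\frac{\rho(w)}{|z-w|^2}\,dw,
\]
which may be as large as $\log(1/h(z))$. The following lemma shows that its weighted average is bounded. It is the counterpart of the back-flow estimate in~\cite[Section~4]{GL1}.

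\begin{lemma}\label{lem:key}
For every $\beta>-1$ and every measurable $\rho:\Om\to[0,1]$,
\begin{equation}\label{eq:key}
\int_\Om J\,\chi h^\beta\rho\,dz\lesssim\Big(1+\frac1{1+\beta}\Big)\int_\Om\chi h^\beta\rho\,dz.
\end{equation}
\end{lemma}

\begin{proof}
The left side is a double integral over pairs with $h(z)\le|z-w|\le\chi(z)/4$. For such a pair, (a) gives $\chi(z)\le2\chi(w)$, so both points lie in $Q_p$. Let $(s,h)$ and $(s',h')$ be the coordinates of $z$ and $w$. We have $|s-s'|\le2|z-w|$ and $h'\le h+|z-w|\le2|z-w|$. Therefore
\[
\frac1{|z-w|^2}\le16\,\mathcal K(z,w),\qquad\mathcal K(z,w):=\frac1{(|s-s'|+\max\{h,h'\})^2}.
\]
The integral of $\mathcal K$ over $s\in\R$, or over $s'\in\R$, equals $2/\max\{h,h'\}$.

\step{Case 1: The region $h'\le h$.}
We use $\rho(w)\le1$ and integrate in $w$ first. Since
\[
\int_0^h\int_\R\mathcal K\,ds'\,dh'=2,
\]
this region contributes at most $C\int\chi(z)h(z)^\beta\rho(z)\,dz$.

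\step{Case 2: The region $h\le h'$.}
We use $\rho(z)\le1$ and $\chi(z)\le2\chi(w)$, and integrate in $z$ first. Since
\[
\int_0^{h'}\int_\R h^\beta\,\mathcal K\,ds\,dh=\frac{2}{1+\beta}\,(h')^\beta,
\]
this region contributes at most $C(1+\beta)^{-1}\int\chi(w)h(w)^\beta\rho(w)\,dw$.
\end{proof}

\subsection{Conclusion of the proof of Proposition~\ref{prop:mass}}

\begin{proof}[Proof of Proposition~\ref{prop:mass}]
We have $M(t)=\int(\chi h^\beta)(Z_{t,0}(z))\,\rho(z,0)\,dz$. A trajectory that starts in $\Om$ stays in $\Om$, where $\chi h^\beta$ is locally Lipschitz and is smooth off finitely many curves. As the flow preserves area, the chain rule applies for almost every $(t,z)$. By \eqref{eq:local} and by \eqref{eq:normal} with $r=h(z)$,
\[
|v\cdot\nabla(\chi h^\beta)|\le Ch^\beta\log(e/h)\,\mathbf 1_{Q_p},
\]
which is integrable. Fubini's theorem shows that $M$ is Lipschitz, with
\[
\frac{dM}{dt}=\int_\Om v\cdot\nabla(\chi h^\beta)\,\rho\,dz.
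\]

Now use (b), the bound $|\om|\le\ep\rho$, and \eqref{eq:normal} with $r=\chi(z)/4$. Almost everywhere on $Q_p$,
\begin{equation}\label{eq:pointwise}
v\cdot\nabla(\chi h^\beta)\le h^\beta\Big(-\big(1-\tfrac\eta3\big)|\beta|\lambda\chi+C_1\ep|\beta|\,\chi J+\mathcal E\Big),
\end{equation}
where $C_1$ depends only on $\Om$ and
\[
\mathcal E=v\cdot\nabla\chi+C_1\ep|\beta|\,\chi\log\frac{4e}\chi.
\]
For small $\ep$ we estimate $\mathcal E$ in the three parts of the box.
\begin{itemize}
\item On $A_p$ we have $\chi=a$, so $\mathcal E\le\frac\eta3|\beta|\lambda\chi$.
\item On $X_p$, property (b) gives $\mathcal E\le-\frac12\lambda a+C\ep\le0$, since $\chi\log(4e/\chi)$ is bounded.
\item On $E_p$ we have $\mathcal E\le C$.
\end{itemize}
Multiply \eqref{eq:pointwise} by $\rho$ and integrate. By Lemma~\ref{lem:key}, the term containing $J$ is at most $\frac\eta3|\beta|\lambda M$ for small $\ep$. This proves \eqref{eq:mass}.
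\end{proof}

\subsection{Passage through the stagnation points}

Let $T>0$. We say that a measurable set $S\subset\cOm$ is \emph{$T$-evacuated} if there is $\ep=\ep(U,S,T)>0$ such that every solution with $0<[\om_{in}]\le\ep$ satisfies:
\begin{enumerate}[(E1)]
\item $m(S,t)\to0$ as $t\to\infty$;
\item $m(S,t)\le C(U,S,T,R)\,e^{-t/T}$, if $\om_{in}$ vanishes outside $\Om_R$.
\end{enumerate}
In (E2) the total mass is at most $\pi R^2$, so only large times matter. The property passes to subsets, to finite unions and to larger $T$. By \eqref{eq:drift},
\[
m(\UU,t)\le m\big(\{x<-R_0-t/2\},0\big).
\]
Hence $\UU$ is $T$-evacuated for every $T>0$.

\begin{lemma}\label{lem:passage}
If $E_p$ is $T$-evacuated, then $A_p$ is $T'$-evacuated, where
\[
T'=\frac{T+\lambda_p^{-1}}{1-\eta}.
\]
\end{lemma}

\begin{proof}
The constants below may depend on $U,\eta,T$, and on $R$ when we prove (E2).

\step{Case 1: Attachment points.}
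Take $\beta=1/(\lambda T)$. Then \eqref{eq:mass} gives
\[
\frac{dM}{dt}\le-\frac{1-\eta}TM+Cm(E_p,t).
\]
So $M(t)\to0$, and $M(t)\le Ce^{-(1-\eta)t/T}$ in the setting of (E2). Splitting the core at height $r>0$ gives $m(A_p,t)\le Cr+a^{-1}r^{-\beta}M(t)$. Optimizing in $r$, we get $m(A_p,t)\le CM(t)^{1/(1+\beta)}$. The claim follows, since $(1+\beta)T=T+\lambda^{-1}$.

\step{Case 2: Separation points.}
Take $\beta=-1/(1+\lambda T)$. Splitting the entrance at height $r$ gives $\int_{E_p}h^\beta\rho\le Cr^{1+\beta}+r^\beta m(E_p,t)$. Optimizing in $r$, we obtain from \eqref{eq:mass}
\[
\frac{dM}{dt}\le-(1-\eta)|\beta|\lambda M+Cm(E_p,t)^{1+\beta}.
\]
Here $|\beta|\lambda=(1+\beta)/T=1/(T+\lambda^{-1})$. So $M(t)\to0$, and $M(t)\le Ce^{-t/T'}$ in the setting of (E2). Finally $m(A_p,t)\le M(t)/a$, because $h^\beta\ge1$ on $A_p$.
\end{proof}

Between stagnation points, a comparison with the unperturbed flow is enough.

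\begin{lemma}\label{lem:transport}
Let $S\subset\cOm$ be compact. Suppose that the backward $U$-trajectory of every point of $S$ enters a relatively open $T$-evacuated subset of $\cOm$. Then $S$ is $T$-evacuated.
\end{lemma}

\begin{proof}
Let $z_0\in S$. Choose $L\ge0$ and a relatively open $T$-evacuated set $S'$ containing $Y_{-L}(z_0)$. By \eqref{eq:gronwall}, there are $\ep>0$ and a neighborhood $S_0$ of $z_0$ in $\cOm$ such that $Z_{t-L,t}(S_0)\subset S'$ whenever $t\ge L$ and $[\om_{in}]\le\ep$. Then $m(S_0,t)\le m(S',t-L)$, so $S_0$ is $T$-evacuated. Finitely many such neighborhoods cover $S$.
\end{proof}

We now argue by induction along the relation $\to$, as is usual for flows without cycles.

\begin{proof}[Proof of Theorem~\ref{thm:main}{\rm(i)} and of \eqref{eq:rate}--\eqref{eq:rateu}]
Fix $T>T_*$. For Theorem~\ref{thm:main}(i), take $T=2T_*$. By Lemma~\ref{lem:orbits}(ii), we can define recursively
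\[
T_p^-=\max\big(\{\eta\}\cup\{T_q^+:q\to p\}\big),\qquad T_p^+=\frac{T_p^-+\lambda_p^{-1}}{1-\eta}.
\]
As $\eta\to0$, $\max_pT_p^+$ tends to $T_*$. Fix $\eta$ with $\max_pT_p^+\le T$, and fix the corresponding boxes.

\step{Step 1: Each core $A_p$ is $T_p^+$-evacuated.}
Assume this for all $q$ with $q\to p$, and let $z\in E_p$. By Lemma~\ref{lem:orbits}(i), the backward trajectory of $z$ enters $\UU$ or converges to some $q\in\PP$. In the second case it enters $A_q$, and $\Psi(z)=\Psi(q)$. Property (c) then shows that $q\to p$. By Lemma~\ref{lem:transport}, $E_p$ is $T_p^-$-evacuated, and Lemma~\ref{lem:passage} completes the induction.

Applying Lemmas~\ref{lem:orbits}(i) and~\ref{lem:transport} once more, we find that
\[
S_*=\cOm\cap\{|z|\le R_0+\|U\|_{L^\infty}+1\}
\]
is $T$-evacuated. This fixes $\ep=\ep(U,T)$.

\step{Step 2: Larger sets, with the same $\ep$.}
Let $R'>0$, $L=2(R'+R_0)$ and $t\ge L$. Consider a particle that lies in $\Om_{R'}$ at time $t$. If it stays in $\{|z|\ge R_0\}$ during $[t-L,t]$, then it lies in $\UU$ at time $t-L$, by \eqref{eq:drift}. Otherwise it lies in $\{|z|<R_0\}$ at some $t'\in[t-L,t]$, and hence in $S_*$ at the integer time $\lfloor t'\rfloor$. Therefore
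\begin{equation}\label{eq:window}
m(\Om_{R'},t)\le m(\UU,t-L)+\sum_{k=\lfloor t-L\rfloor}^{\lfloor t\rfloor}m(S_*,k).
\end{equation}
For fixed $R'$, the right side tends to zero. Next, split $\om$ at $|z|=R'$ and use \eqref{eq:kernel} and \eqref{eq:uinfty}:
\begin{equation}\label{eq:ulocal}
\|u(t)\|_{L^\infty(\Om_{R'/2})}\lesssim\|\om_{in}\|_{L^\infty}\,m(\Om_{R'},t)^{1/2}+\frac{\|\om_{in}\|_{L^1}}{R'}.
\end{equation}
Letting $t\to\infty$ and then $R'\to\infty$ proves \eqref{eq:main}.

Now let $\om_{in}$ vanish outside $\Om_R$. Then \eqref{eq:window} with $R'=R$ gives \eqref{eq:rate}. With $R'=t/4$ it gives
\begin{equation}\label{eq:expanding}
m(\Om_{t/4},t)\le C(U,T,R)\,e^{-t/(2T)}\quad\text{for }t\ge4R_0.
\end{equation}
Inserting this in \eqref{eq:ulocal}, and using $\|\om_{in}\|_{L^1}\le\pi R^2\|\om_{in}\|_{L^\infty}$, we get \eqref{eq:rateu} for large $t$. For bounded $t$ it follows from \eqref{eq:uinfty}.
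\end{proof}

\subsection{Optimality of the exponent}

\begin{proof}[End of the proof of Theorem~\ref{thm:rate}]
Suppose that \eqref{eq:rate} holds for some $T,\ep>0$. Take a chain $p_1\to\dots\to p_k$ that attains \eqref{eq:Tstar}. The stream function has the same value $\Psi_0$ at all its points. Each link is either a trajectory in $\Om$ or one of the two arcs of some $\p\Ob_j$. In the second case, choose the arc that has the fluid on its left. Take $R$ so large that the chain and its links lie in $\{|z|<R-1\}$.

Apply \eqref{eq:rate} to $\om_{in}=\delta\mathbf 1_{\Om_R}$, and let $\delta\to0$ with $t$ fixed. By \eqref{eq:gronwall} and Fatou's lemma,
\begin{equation}\label{eq:passive}
\big|\{z\in\Om_R:Y_t(z)\in\Om_R\}\big|\le Ce^{-t/T}.
\end{equation}

We have $\Psi<\Psi_0$ immediately to the left of each link, and near each $p_i$ the set $\Om\cap\{\Psi<\Psi_0\}$ is a single sector. So for small $\psi>0$, a streamline with $\Psi=\Psi_0-\psi$ follows the whole chain on its left. In Morse coordinates near $p_i$, the sector is $\{\xi_1,\xi_2>0\}$, and
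\[
\Psi=\Psi_0-\lambda_{p_i}\xi_1\xi_2,\qquad\dot\xi=\lambda_{p_i}\big(1+O(|\xi|)\big)(\xi_1,-\xi_2).
\]
The streamline thus crosses a fixed small neighborhood of $p_i$ in time $\lambda_{p_i}^{-1}\log(1/\psi)+O(1)$. Starting from a fixed transversal just before $p_1$, it stays in $\Om_R$ for a time at least $T_*\log(1/\psi)-C_0$, with $C_0$ independent of $\psi$.

In the coordinates given by $\psi$ and the travel time $t'$ from the transversal, the area element is $d\psi\,dt'$. For large $t$, the set in \eqref{eq:passive} contains all points with $0<t'<1$ and $0<\psi<e^{-(t+1+C_0)/T_*}$. Its area is therefore at least $ce^{-t/T_*}$ with $c>0$, and so $T\ge T_*$.
\end{proof}

\subsection{Convergence of the forces}

We eliminate the pressure with an auxiliary potential, a device due to Quartapelle and Napolitano~\cite{QN}.

\begin{proof}[Proof of Theorem~\ref{thm:force}]
In velocity form the Euler equations read
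\[
\p_tu+\om v^\perp+\nabla B=0,\qquad B=P+\tfrac12|v|^2,
\]
where $-\nabla B$ is the gradient part of $\om v^\perp$ in the Helmholtz decomposition of $L^2(\Om)$. In particular $P$ has a trace on $\p\Om$, and $\mathbf F_j$ is well defined.

Fix $j$ and a unit vector $e$. Let $\Phi$ be a bounded harmonic function with $\p_n\Phi=e\cdot n$ on $\p\Ob_j$ and $\p_n\Phi=0$ on the other obstacles. It exists because the data have mean zero, and $\nabla\Phi=O(|z|^{-2})$. By the definition of $B$ and an integration by parts,
\[
\int_\Om\om v^\perp\cdot\nabla\Phi\,dz=-\int_\Om\nabla B\cdot\nabla\Phi\,dz=\int_{\p\Ob_j}B\,e\cdot n.
\]
There is no term at infinity. Indeed, $\nabla\Phi$ has no flux through large circles, and $\nabla B\in L^2$ implies that $B$ has bounded oscillation on a sequence of circles with radii tending to infinity. Hence
\[
\mathbf F_j\cdot e=\frac12\int_{\p\Ob_j}|v|^2\,e\cdot n-\int_\Om\om v^\perp\cdot\nabla\Phi\,dz.
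\]
It follows that, for every $R'\ge2R_0$,
\[
|\mathbf F_j(t)-\mathbf F_j^U|\lesssim\|u(t)\|_{L^\infty(\Om_{R'/2})}+\|\om(t)\|_{L^1(\Om_{R'})}+(R')^{-2}\|\om_{in}\|_{L^1}.
\]
The convergence follows from \eqref{eq:main}. For data with bounded support, take $R'=t/4$ and use \eqref{eq:ulocal} and \eqref{eq:expanding}. Finally, Blasius' formula and \eqref{eq:laurent} give
\[
\sum_j(\mathbf F_j^U)^*=\frac i2\oint_{|z|=R_0}(U^*)^2\,dz=i\Gamma,
\]
that is, $\sum_j\mathbf F_j^U=(0,-\Gamma)$.
\end{proof}

\section{Trapped vortices}\label{sec:trapping}

We now prove Theorem~\ref{thm:main}(ii). Suppose that $U\cdot\tau$ does not change sign on some $\p\Ob_j$. Then either it has no zero there, or it has a zero whose order $k$ in \eqref{eq:expansion} is even. We treat the two cases in turn.

\subsection{Closed streamlines}

Suppose that $U\ne0$ on $\p\Ob_j$. The nearby level curves of $\Psi$ are closed. So there are a closed annular region $S\subset\Om$ and numbers $\Psi_0\in\R$, $\sigma>0$ such that $\Psi=\Psi_0\pm3\sigma$ on the two boundary curves of $S$.

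For $\om\in C(S)$, extended by zero, let $\mathcal G\om$ be the stream function of its velocity $u$, normalized to vanish at a fixed point of $S$. Then $\mathcal G\om$ is $C^1$, and $\mathcal G$ is bounded on $C(S)$ by \eqref{eq:uinfty}. Take $g\in C_c^\infty((-\sigma,\sigma))$ with $0\le g\le1$ and $g(0)=1$. For small $\ep$, the map
\[
\om\mapsto\ep\,g(\Psi+\mathcal G\om-\Psi_0)
\]
is a contraction of $C(S)$, and its fixed point satisfies $|\om|\le\ep$ and $|\mathcal G\om|\le\sigma$. This $\om$ vanishes near $\p S$, and it is nonzero by the intermediate value theorem. On $S$ it is a function of the total stream function $\Psi+\mathcal G\om$. It is therefore a $C^1$ steady solution, of size $O(\ep)$ in $L^1\cap L^\infty$.

\subsection{A point vortex near a degenerate stagnation point}

Suppose now that \eqref{eq:expansion} holds at $p\in\p\Om$ with $k\ge2$, and use the coordinates of Lemma~\ref{lem:expansion}. We find an equilibrium of a weak point vortex at distance $r$ from $p$, and then replace it by a vortex with a finite core. The method, a reduction to finite dimensions followed by a degree argument, is standard in vortex desingularization; see~\cite{CLW}. The point here is that the ambient strain is $O(r^{k-1})$, so the vorticity in the core can be small.

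Let $\HH=\{y>0\}$, and define
\[
\mu_r=4\pi b\sin(\pi/k)\,r^{k+1},\qquad V_r(z,w)=U(z)+\mu_rH(z,w).
\]

\begin{lemma}\label{lem:point}
As $r\to0$, locally uniformly on $\HH\times\HH$,
\begin{equation}\label{eq:blowup}
r^{-k}V_r^*(rz,rw)\to W(z,w):=b\Big(z^k+\frac{2i\sin(\pi/k)}{z-\bar w}\Big),
\end{equation}
and $(\nabla_zV_r)(rz,rw)=O(r^{k-1})$. Moreover, there is a closed disk $\mathcal D\subset\HH$ such that $z\mapsto W(z,z)$ does not vanish on $\p\mathcal D$ and has nonzero winding number along it.
\end{lemma}

\begin{proof}
Let $r\to0$ and $w_r\to w\in\HH$. Put $K_r(z)=rK(rz,rw_r)$, extended by zero outside $r^{-1}\Om$. This field is divergence-free in $\R^2$, and $|K_r(z)|\lesssim|z-w_r|^{-1}$ by \eqref{eq:kernel}. The functions $(K_r-K_0(\cdot-w_r))^*$ are holomorphic in $r^{-1}\Om$. By the maximum principle they are bounded on compact subsets of $\HH$. Along a subsequence they converge locally uniformly in $\HH$, and $K_r$ converges in $L^1_{loc}(\R^2)$ to a divergence-free field $K_\infty$ that vanishes for $y<0$.

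Subtract from $K_\infty$ the half-plane kernel $(K_0(z-w)-K_0(z-\bar w))\mathbf 1_\HH(z)$. The difference has a Lipschitz stream function that is harmonic in $\HH$ and constant for $y\le0$, and whose gradient tends to zero at infinity. By odd reflection and Liouville's theorem, the difference is zero. The sequences were arbitrary, so $rH(rz,rw)\to-K_0(z-\bar w)$ locally uniformly on $\HH\times\HH$. Since $K_0^*(z)=1/(2\pi iz)$, this and \eqref{eq:expansion} give \eqref{eq:blowup}. The gradient bound follows from Cauchy's estimate.

In polar coordinates $z=\varrho e^{i\vartheta}$,
\[
W(z,z)=b\Big(\varrho^ke^{ik\vartheta}+\frac{\sin(\pi/k)}{\varrho\sin\vartheta}\Big).
\]
This vanishes at $(\varrho,\vartheta)=(1,\pi/k)$, which lies in $\HH$ because $k\ge2$. At that point, the $\varrho$-derivative is the real number $-b(k+1)$, and the $\vartheta$-derivative has imaginary part $-bk$. The zero is thus nondegenerate, and we take for $\mathcal D$ a small disk around it.
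\end{proof}

\subsection{The vortex core}

Let $J_l$ denote the Bessel functions, and let $j_0\in(2,3)$ be the first positive zero of $J_0$. On $\D=\{|\xi|\le3\}$ define
\[
\varphi_0(\xi)=
\begin{cases}
J_0(|\xi|),&|\xi|\le j_0,\\
j_0J_0'(j_0)\log(|\xi|/j_0),&|\xi|\ge j_0,
\end{cases}
\]
and put
\[
m_0=\int_\D(\varphi_0)_+,\qquad\NN\theta(\xi)=-\frac1{2\pi}\int_\D\log|\xi-\xi'|\,\theta(\xi')\,d\xi'.
\]
The function $\varphi_0$ is $C^1$. It is positive in $\D_0=\{|\xi|<j_0\}$ and negative for $|\xi|>j_0$. The difference $\varphi_0-\NN(\varphi_0)_+$ is radial and harmonic, so it equals a constant $-\alpha_0$.

\begin{lemma}\label{lem:core}
There are $\sigma>0$ and a Lipschitz map $g\mapsto\varphi[g]$, from $\{g\in C(\D):\|g\|_{L^\infty}\le\sigma\}$ to $C(\D)$, such that $\varphi=\varphi[g]$ satisfies
\[
\varphi-\NN\varphi_+-g\ \text{ is affine},\qquad\int_\D\varphi_+=m_0,\qquad\varphi\le2,\qquad\varphi|_{\p\D}<0.
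\]
\end{lemma}

\begin{proof}
Consider the map of $C(\D)\times\R\times\R^2$ into itself given by
\[
\mathcal F(\varphi,\alpha,\nu)=\Big(\varphi-\NN\varphi_++\alpha+\nu\cdot\xi,\ \int_\D\varphi_+,\ \int_\D\xi\varphi_+\Big).
\]
It sends $(\varphi_0,\alpha_0,0)$ to $(0,m_0,0)$. If $\varphi_1,\varphi_2$ are within $\sigma'$ of $\varphi_0$, then
\[
\big|(\varphi_1)_+-(\varphi_2)_+-\mathbf 1_{\D_0}(\varphi_1-\varphi_2)\big|\le|\varphi_1-\varphi_2|\,\mathbf 1_{\{|\varphi_0|\le\sigma'\}}.
\]
The area of $\{|\varphi_0|\le\sigma'\}$ tends to zero with $\sigma'$, and $\NN:L^2(\D)\to C(\D)$ is compact. Hence, on small neighborhoods of $(\varphi_0,\alpha_0,0)$, the map $\mathcal F$ differs by a map of arbitrarily small Lipschitz constant from
\[
\mathcal L(f,\alpha,\nu)=\Big(f-\NN(\mathbf 1_{\D_0}f)+\alpha+\nu\cdot\xi,\ \int_{\D_0}f,\ \int_{\D_0}\xi f\Big),
\]
and $\mathcal L$ is a compact perturbation of the identity.

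Suppose that $\mathcal L(f,\alpha,\nu)=0$. Then $-\Delta f=f$ in $\D_0$, so the $l$-th angular Fourier coefficient of $f$ there is $c_lJ_{|l|}(|\xi|)$. Since $J_0,J_1>0$ on $(0,j_0)$, the two integral conditions give $c_0=c_{\pm1}=0$. For $|l|\ge2$, the $l$-th coefficient of $f$ equals that of $\NN(\mathbf 1_{\D_0}f)$. So it is $C^1$ across $|\xi|=j_0$, and it is a multiple of $|\xi|^{-|l|}$ outside. Matching at $j_0$ gives
\[
0=c_l\big(j_0J_{|l|}'(j_0)+|l|J_{|l|}(j_0)\big)=c_l\,j_0J_{|l|-1}(j_0).
\]
The first positive zero of $J_{|l|-1}$ exceeds $j_0$, so $c_l=0$. Thus $f=0$ in $\D_0$. It follows that $\alpha=0$, $\nu=0$ and $f=0$ on $\D$.

By the Fredholm alternative, $\mathcal L$ is invertible. The contraction principle then gives a local Lipschitz inverse of $\mathcal F$. We let $\varphi[g]$ be the first component of $\mathcal F^{-1}(g,m_0,0)$. The last two properties hold for small $\sigma$ by continuity.
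\end{proof}

\subsection{Conclusion of the proof of Theorem~\ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:main}{\rm(ii)} in the degenerate case]
Fix $\ep>0$, and put $\ep'=\ep\sign b$. For small $r$, define $\delta>0$ by $\ep'm_0\delta^2=\mu_r$. Since $k\ge2$, we have $\delta=o(r)$ as $r\to0$.

Let $q\in r\mathcal D$ and $\|g\|_{L^\infty}\le\sigma$, and put $\theta=\varphi[g]_+$. Define $\om(q+\delta\xi)=\ep'\theta(\xi)$ for $\xi\in\D$, and $\om=0$ elsewhere. Then $\om$ has compact support in $\Om$ and $\int\om=\mu_r$. The total velocity in the core is
\begin{gather*}
v(q+\delta\xi)=-\ep'\delta\,\nabla^\perp\NN\theta(\xi)+V(q+\delta\xi),\\
V(z):=\frac1{m_0}\int_\D V_r(z,q+\delta\xi')\,\theta(\xi')\,d\xi'.
\end{gather*}
As $V$ is divergence-free, we can define $\tilde g\in C^1(\D)$ by
\[
\tilde g(0)=0,\qquad-\ep'\delta\,\nabla^\perp\tilde g(\xi)=V(q+\delta\xi)-V(q).
\]
The function $\tilde g$ is linear in $\theta$, and Lemma~\ref{lem:point} gives $\|\tilde g\|_{L^\infty}\lesssim\ep^{-1}r^{k-1}\|\theta\|_{L^1}$. For small $r$, the map $g\mapsto\tilde g$ is therefore a contraction of the ball of radius $\sigma$, uniformly in $q$. It depends continuously on $q$, and so does its fixed point.

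For this fixed point, $\varphi=\varphi[g]$ is $C^1$. By Lemma~\ref{lem:core}, there is a constant vector $c(q)$ such that
\begin{equation}\label{eq:core}
v(q+\delta\xi)=-\ep'\delta\,\nabla^\perp\varphi(\xi)+c(q),\qquad\xi\in\D.
\end{equation}
Multiply \eqref{eq:core} by $\theta=\varphi_+$ and integrate. We have $\int\theta\,\nabla^\perp\varphi=0$, and $\int\theta\,\nabla^\perp\NN\theta=0$ because $K_0$ is odd. Hence
\[
c(q)=\frac1{m_0^2}\iint_{\D\times\D}V_r(q+\delta\xi,q+\delta\xi')\,\theta(\xi)\theta(\xi')\,d\xi\,d\xi'.
\]
Thus $c$ is continuous. By \eqref{eq:blowup} and $\delta=o(r)$, the functions $r^{-k}c(rz)^*$ converge to $W(z,z)$ uniformly on $\mathcal D$. For small $r$ they have nonzero winding number along $\p\mathcal D$, so $c(q)=0$ for some $q\in r\mathcal D$.

For this $q$, \eqref{eq:core} shows that $\om v$ is a constant multiple of $\nabla^\perp(\om^2)$. Hence $\Div(\om v)=0$, and $\om$ is a nonzero Lipschitz steady solution. It satisfies $\|\om\|_{L^\infty}\le2\ep$ and $\|\om\|_{L^1}=|\mu_r|$. Since $\ep$ is arbitrary and $r$ can be taken arbitrarily small, the proof is complete.
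\end{proof}

\section{Discussion}\label{sec:discussion}

For smooth bodies in a planar ideal fluid, weak vorticity does not resolve d'Alembert's paradox. Under \eqref{H} it is carried away, and the force returns to its classical value. A simple stagnation point only delays the escape, by adding $1/\lambda_p$ to the time constant. Arbitrarily weak vorticity can be trapped only when the stream circulates in one direction around some obstacle.

Several questions are not settled here. We do not know whether \eqref{eq:rate} holds at $T=T_*$, or whether one value of $\ep$ serves for all $T>T_*$. Smoothness of the boundary is used in Lemma~\ref{lem:kernel}, so airfoils with a sharp trailing edge are not covered. The proof also relies on the transport of $|\om|$ with a uniform bound. It therefore says nothing about viscous boundary layers, which create vorticity, or about the three-dimensional instability proposed in~\cite{HJ}, which stretches it.

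\end{document}
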